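# The Schelling model segregates for every intolerance between 1/4 and 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the final state of the long-range Schelling model, or threshold voter model, in every dimension $d\ge2$ and for every intolerance $\tau\in(1/4,1/2)$. After an exponential rescaling it converges to a randomly coloured Poisson–Voronoi tessellation in an explicit norm. Variational problems for a continuum automaton give the exact exponential sizes of the cells and of the monochromatic region containing a given site. This confirms the critical value proposed by Durrett and Steif in 1993.

## 1. Introduction

Fix $d\ge2$ and a convex body $K=-K\subset\mathbb R^d$ of volume 1. The *sites* are the points of $\Lambda=w^{-1}\mathbb Z^d$. Put
$$K_x=x+K,\qquad N=\#(K\cap\Lambda),\qquad \mu(A)=\#(A\cap\Lambda)/N .$$
Initially the sites carry independent fair signs. Let $\tau_w\to\tau$. A site $x$ is *unhappy* if the sites of $K_x$ that share its sign have $\mu$-measure less than $\tau_w$. We treat two dynamics:

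- **Glauber:** each unhappy site flips at rate 1.
- **Synchronous:** all unhappy sites flip at times $1,2,\dots$

"Whp" means with probability tending to 1 as $w\to\infty$.

### Previous results

Durrett and Steif [DS] studied threshold voter systems with parameter $\theta=1-\tau$. They proposed, and gave results supporting, the following picture for $d\ge 2$: most sites never flip if $\tau<1/4$, and large single-type regions form if $1/4<\tau<1/2$.

The strongest later results concern $d=2$, square neighbourhoods and Glauber dynamics.

- For $\tau<1/4$ the configuration is almost static (Barmpalias, Elwes and Lewis-Pye [BEL]).
- For $\tau$ close to $1/2$, the monochromatic region of a site has exponential *expected* size (Immorlica, Kleinberg, Lucier and Zadimoghaddam [IKLZ]).
- Omidvar and Franceschetti [OF1] extended this to $\tau>0.433$, and to $\tau>0.344$ for "almost monochromatic" regions.
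- They proved exponential size *whp* for $\tau>0.488$ [OF2], and then for $\tau>0.433$ [OF3]. Their upper and lower exponents do not match.

I know of no previous proof of segregation for $1/4<\tau<0.344$, and of no exact exponent or scaling limit for any $\tau\in(1/4,1/2)$.

### The result

Let $\xi$ be a mean-one exponential variable in the Glauber case, and let $\xi=1$ in the synchronous case. Define
$$G(p)=\int_K\mathbb P(\xi>|p\cdot z|)\,dz,\qquad \Theta=\{p:G(p)\ge4\tau-1\},\qquad \|x\|=\max_{p\in\Theta}p\cdot x .$$
Give independent fair signs to the points of a unit-intensity Poisson process in $\mathbb R^d$. Let $\chi(x)$ be the sign of the point that is $\|\cdot\|$-nearest to $x$.

A *profile* is a measurable $v:\mathbb R^d\to[0,1]$ equal to $1/2$ outside a bounded set. It represents an initial density of minus sites. Its cost is
$$H(v)=\int\big[v\log (2v)+(1-v)\log(2-2v)\big]\,dx .$$
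Run the continuum automaton
$$A_0=\varnothing,\qquad A_{k+1}=\Big\{x:\int_{K_x\setminus A_k}v<\tau\Big\},$$
and put $Z(v)=\mathbb R^d\setminus\bigcup_kA_k$. Let $I=\inf\{H(v):Z(v)=\varnothing\}$. Let $J$ be the infimum of $H(v)$ over profiles for which some nonempty compact $X$ satisfies
$$\int_{K_x\cap X}\big(1-v1_{Z(v)}\big)>\tau\qquad\text{for all }x\in X. \tag{1}$$

**Theorem 1.** Let $d\ge2$ and $1/4<\tau<1/2$. Then $0<J\le I<\infty$, and there are lengths $L=e^{(I/d+o(1))N}$ such that the following hold for both dynamics.

**(a)** Fix $x_1,\dots,x_k\in\mathbb R^d$ and $0<\alpha<J/d$. Whp, each ball $B(Lx_i,e^{\alpha N})$ becomes monochromatic and then never changes. The signs of these balls converge jointly in law to $(\chi(x_1),\dots,\chi(x_k))$.

**(b)** Fix $\eta>0$. Whp, at all sufficiently large times, the largest monochromatic axis-parallel cube containing the origin has between $e^{(J-\eta)N}$ and $e^{(J+\eta)N}$ sites.

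For $\tau<1/4$ the origin whp never flips (the short proof is recalled in Section 2). So the critical value is $\tau=1/4$, that is, $\theta=3/4$. The cases $\tau=1/4$ and $\tau=1/2$ are not treated.

### Method

The starting point is Pivato's idea [P] that a long-range threshold automaton converges to a convolve-and-threshold automaton on $\mathbb R^d$, and that its finite structures pass to the limit. We apply this to the rare structures that start or resist growth. Pivato's convergence needs the threshold level sets to be null. Optimal rare configurations need not have this property, so we use monotonicity instead.

The main step is Proposition 4: a cascade of flips that travels far must fill a large ball, uniformly in $w$ and in an imperfect background. Regularity of this kind was proved for homogeneous planar threshold growth by Bohman, using an energy count, and by Bohman and Gravner [Bo, BG]. Gravner and Griffeath introduced the polar description of growth shapes [GG1], and obtained Voronoi limits for automata with many types [GG2]. The use of stable balls and of a race between nuclei follows [IKLZ].

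## 2. Preliminaries

Constants $C,c>0$ depend only on $K$ and $\tau$. The parameters $\varepsilon,\delta,m,R$ are fixed before $w\to\infty$, and all statements are for large $w$. Balls are closed. Balls and distances are Euclidean unless $\|\cdot\|$ is specified. Fix $\kappa\ge1$ with $K\subset B(0,\kappa)$. Sites $x,y$ are *adjacent* if $y\in K_x$.

In both dynamics, $x$ first flips when its total time spent unhappy reaches $\xi_x$. Here the $\xi_x$ are independent copies of $\xi$, independent of the initial signs. Almost surely no site stays unhappy forever without flipping.

**Lemma 2.** $\Theta$ is a symmetric convex body, and $G>4\tau-1$ in its interior.

*Proof.* The function $G$ is even, continuous and positive. It equals 1 at 0 and tends to 0 at infinity. So it suffices to show that $1/G$ is convex.

Busemann's theorem [Bu] says that for a symmetric convex body $D\subset\mathbb R^n$, the function $u\mapsto|u|/\mathrm{vol}_{n-1}(D\cap u^\perp)$ is a norm. For $D=K\times[-1,1]$ and $u=(p,-1)$, its value is the synchronous $1/G(p)$. For
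$$D=\{(z,s,y)\in K\times\mathbb R\times\mathbb R^k:\ |s|/k+2|y|_\infty\le1\},\qquad u=(p,-1,0),$$
its value is the reciprocal of $\int_K(1-|p\cdot z|/k)_+^k\,dz$. Letting $k\to\infty$ gives the Glauber case. ∎

### Cores

A *core* is a nonempty finite set $Y$ of sites with $\mu(K_y\cap Y)\ge\tau_w$ for all $y\in Y$. Once a core is monochromatic, it never changes.

Put $\lambda=1-2\tau$. Since $\tau>1/4$, we can fix $\beta$ with $\max(\tau,\lambda)<\beta<1/2$. Every hyperplane through 0 bisects $K$, so there is $R_0$ such that
$$|K_x\cap B|\ge\beta\quad\text{if $B$ is a ball of radius at least $R_0$ and }\operatorname{dist}(x,B)\le1/R_0. \tag{2}$$
In particular, the sites of such a ball form a core.

### Cells

Let $M$ be the set of initially minus sites. Tile $\mathbb R^d$ by cubes of small side $\delta$, called *cells*. A cell is *light* if its fraction of $M$-sites is below $1/2-\delta$, and *heavy* if that fraction is above $1/2+\delta$. It is *bad* if it is light or heavy, or if, for either initial sign, the empirical distribution function of the $\xi_y$ over its sites of that sign differs somewhere from that of $\xi$ by more than $\delta$.

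Cells are independent. By the Hoeffding and Dvoretzky–Kiefer–Wolfowitz inequalities, each is bad with probability at most $e^{-c_\delta N}$. Hence, for any $a>0$, there is $m$ such that
$$\mathbb P(\text{a given set of diameter }N^{O(1)}\text{ meets more than $m$ bad cells})\le e^{-aN}. \tag{3}$$

We repeatedly use three estimates:

- A cell $q$ that is not bad has $2\mu(M\cap q)=(1+O(\delta))|q|$.
- The cells meeting the boundary of a convex subset of $K_x$ have total volume at most $C\delta$.
- $|K_x\triangle K_y|\le C|x-y|$.

For example, suppose $K_x$ meets no bad cell, $p\in2\Theta$ and $|e|\le\delta$. Summing over cells gives
$$\Big|\mu\{y\in M\cap K_x:\ \xi_y>p\cdot(x-y)+e\}-\frac{1+G(p)}4\Big|\le C\delta . \tag{4}$$
Indeed, $\int_K\mathbb P(\xi>p\cdot z+e)\,dz$ equals $(1+G(p))/2$ at $e=0$, and it is Lipschitz in $e$ near 0, uniformly in $p$.

(If instead $\tau<1/4$, take $\beta\in(2\tau,1/2)$ in (2). Whp the plus sites of $B(0,R_0)$ form a core, and so do its minus sites. Then nothing in that ball ever flips.)

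### Legal sets

A finite set $F\subset M$ is *legal* if it has an ordering $x_1,x_2,\dots$ with
$$\mu\big(K_{x_i}\cap M\setminus\{x_1,\dots,x_{i-1}\}\big)<\tau_w\quad\text{for all }i.$$
Unions, initial segments and connected components of legal sets are legal. For small $\delta$ we also have:

**(L1)** If $x$ is the first site of a legal set, then $K_x$ meets a light cell.

**(L2)** If a legal set $F$ contains $M\cap B(a,R_0)$ and no heavy cell meets $B(a,r+\kappa)$, then $F\cup(M\cap B(a,r))$ is legal.

For (L2), increase the radius in steps of $1/R_0$. By (2), each new site sees remaining minus mass at most $(1-\beta)/2+C\delta<\tau_w$.

For bounded $D$, let $[D]$ be the largest legal set $F$ with $F+K\subset D$. By maximality,
$$\mu(K_x\cap M\setminus[D])\ge\tau_w\quad\text{if }x\in M\setminus[D]\text{ and }K_x\subset D. \tag{5}$$
We say that:

- $D$ *nucleates* if $M\cap B\subset[D]$ for some ball $B\subset D$ of radius $R_0$;
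- $D$ *has a core* if $M\cap Y\subset[D]$ for some core $Y\subset D$.

The first event implies the second. Both depend only on $M\cap D$ and are preserved when $D$ is enlarged. Both are decreasing in $M$: if $M'\subset M$ and $F$ is legal for $M$, then $F\cap M'$ is legal for $M'$.

These notions describe the growth of plus. Exchanging the signs gives their *minus versions*.

## 3. A long cascade fills a ball

**Lemma 3.** For each $s>0$ there is $\gamma\in(0,1/2]$ with the following property. If $\Gamma$ is closed, $x\in\Gamma$, and $B\ni0$ is a ball of radius at least $s$, then
$$|K_x\cap(\Gamma+B)|\ge(1-\gamma)|K_x\cap\Gamma|+\gamma\beta .$$

*Proof.* Take $x=0$, choose an integer $n\ge\max(2,R_0/s)$, and put $\Delta=K\cap(\Gamma+B)\setminus\Gamma$. For $z\in(K\cap nB)\setminus\Gamma$, consider the chain $0,z/n,2z/n,\dots,z$. Its first point outside $\Gamma$ lies in $\Delta$. Thus
$$(K\cap nB)\setminus\Gamma\subset\bigcup_{k=1}^n\frac nk\Delta .$$
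By (2), $\beta-|K\cap\Gamma|\le n^{d+1}|\Delta|$. Since $\Gamma\subset\Gamma+B$, we may take $\gamma=n^{-d-1}$. ∎

**Proposition 4.** Let $\delta$ be sufficiently small, depending only on $K$ and $\tau$. For every $m$ there is $R\ge\kappa$ with the following property. Every connected legal set of diameter greater than $R$ contains a site $x$ such that $B(x,R)$ nucleates or meets more than $m$ bad cells.

*Proof.* We count adjacent pairs of flipped sites in two ways. One count uses the order of flipping, and the other uses depth inside the flipped region.

We will choose $r\ge 2\kappa$ large depending on $m$, and then $R$ large depending on $r$. Add the sites of the given set in legal order. In one step, the largest component diameter increases from $\Delta$ to at most $2\Delta+2\kappa$. So, as in [AL], there is a connected legal subset $F_0$ with diameter in $[r,3r]$. Translate so that $0\in F_0$.

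Suppose that $D=B(0,R)$ meets at most $m$ bad cells and does not nucleate. Put
$$F=[D]\supset F_0,\qquad \nu=2\mu|_F,\qquad \varphi(x)=\operatorname{dist}(x,M\setminus F),\qquad h(x)=\nu(K_x).$$
Fix a legal ordering of $F$. For $x\in F$, define
$$e(x)=\nu\{y\in K_x:y\text{ precedes }x\},\qquad u(x)=\nu\{y\in K_x:\varphi(y)\ge\varphi(x)\}.$$
On $F$, each of $h,e,u$ is at most 2.

Let $\Omega$ be the set of $x\in F$ for which $B(x,R_0+3\kappa)$ lies in $D$ and meets no bad cell. Fix $s>0$ such that $|K_x\triangle K_y|\le\lambda/8$ whenever $|x-y|\le2s$.

*Step 1: local estimates.* We claim that for $x\in\Omega$,
$$e(x)\ge\lambda-C\delta,\qquad u(x)\le\lambda+C\delta-c\,1_{\{\varphi(x)>2s\}},\qquad h(x)\le\tfrac54\lambda\ \text{ if }\varphi(x)\le2s. \tag{6}$$

The first bound follows from legality and $\mu(M\cap K_x)\ge1/2-C\delta$.

Put $t=\varphi(x)$. Since $D$ does not nucleate, $t\le R_0$. Choose $y\in M\setminus F$ with $|x-y|=t$. By (5), $h(y)\le\lambda+C\delta$. This gives the third bound. It also gives the second when $t\le4\rho$, where $\rho=\delta\sqrt d$ is the cell diameter. We take $\delta$ small enough that $4\rho\le s$.

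Now suppose $t>4\rho$, and let $\Gamma=\{\varphi\ge t-\rho\}$. This set contains $x$ and every cell meeting $\{\varphi\ge t\}$. Hence
$$u(x)\le|K_x\cap\Gamma|+C\delta .$$
On $\Gamma'=\Gamma+B(0,t-3\rho)$ we have $\varphi\ge2\rho$. So all $M$-sites in cells meeting $\Gamma'$ belong to $F$. Let $y'$ be the point of $[x,y]$ at distance $3\rho$ from $y$. Then
$$|K_{y'}\cap\Gamma'|\le h(y)+C\delta\le\lambda+C\delta .$$
The left side equals $|K_x\cap(\Gamma+B)|$, where $B=B(x-y',t-3\rho)$ contains 0. Therefore $|K_x\cap\Gamma|\le\lambda+C\delta$. If $t>2s$, then $B$ has radius at least $s$, and Lemma 3 improves this bound to $\lambda-\gamma(\beta-\lambda)+C\delta$. This proves (6).

*Step 2: the double count.* Put $g(x)=\exp(-|x|/r)$ and
$$E=\int gh\,d\nu,\qquad a=\int_\Omega g\,d\nu,\qquad a'=\int_{\Omega\cap\{\varphi>2s\}}g\,d\nu,\qquad b=\int_{F\setminus\Omega}g\,d\nu .$$
For $R$ large, $b\le Cm+CR^d\exp(-R/r)\le C(m+1)$.

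The set $F_0$ contains at least $cr$ sites that are pairwise more than $2\kappa$ apart. All but $Cm$ of them lie in $\Omega$, and those have $h\ge\lambda/2$ by (6). Their neighbourhoods are disjoint, and $g\ge\exp(-4)$ on them. Hence $a\ge cr-C(m+1)$.

The quantity $E$ is a sum over ordered adjacent pairs in $F$, weighted by $g$ at the first site. The values of $g$ at adjacent sites differ by a factor of at most $\exp(\kappa/r)$. Charge each unordered pair first to its later site, and then to a site at which $\varphi$ is no larger than at the other. This gives
$$2\exp(-\kappa/r)\int ge\,d\nu\ \le\ E\ \le\ 2\exp(\kappa/r)\int gu\,d\nu .$$
Write $\omega=C(\delta+1/r+b/a)$. The three bounds in (6) now give
$$2\lambda-\omega\ \le\ \frac Ea\ \le\ \min\Big\{2\lambda-2c\frac{a'}a,\ \ \frac54\lambda+2\frac{a'}a\Big\}+\omega .$$
The first upper bound forces $a'/a\le\omega/c$. The second then forces $3\lambda/4\le2\omega+2\omega/c$. This is false if $\delta$ is small and $r$ is large in terms of $m$. ∎

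**Corollary 5.** For every $m$ there is $R'$ with the following property. Suppose that at most $m$ bad cells lie within distance $R$ of a cube $Q$. If $Q$ nucleates, or has a core, then the same is true of $B(x,R')$ for some site $x\in Q$.

*Proof.* If a component of $[Q]$ has diameter greater than $R$, apply Proposition 4. Otherwise, $[Q]\cap X\subset[D]$ whenever $D$ contains the $(R+\kappa)$-neighbourhood of $X$. So it suffices to find a witness of bounded diameter. For nucleation, the witness is already a ball of radius $R_0$.

Let $Y$ witness that $Q$ has a core. By (L1), $[Q]$ lies within $R+\kappa$ of the at most $m$ bad cells. Suppose that some $y\in Y$ is farther than a large constant from all these cells. Each cell, enlarged by a fixed distance, then subtends a small angle at $y$. Since $d\ge2$, some ray from $y$ stays farther than $R+R_0+3\kappa$ from all of them.

Slide a ball of radius $R_0$ along this ray from infinity, until it first touches $Y$, at $y'$ say. The set $Y\cap K_{y'}$ consists of initially plus sites outside the interior of the ball. By (2), its measure is at most $(1-\beta)/2+C\delta<\tau_w$. This is a contradiction.

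So $Y$ lies within bounded distance of $m$ cells. Any component of $Y$ is then a core of bounded diameter. ∎

## 4. The continuum limit and the exponents

Fix $\ell\in w^{-1}\mathbb Z$ with $\ell\sim N^5$.

**Proposition 6.** We have $0<J\le I<\infty$. Uniformly over cubes $Q$ of side $\ell$,
$$\mathbb P(Q\text{ nucleates})=e^{-(I+o(1))N},\qquad \mathbb P(Q\text{ has a core})=e^{-(J+o(1))N}.$$

*Proof.* For any profile, the sets $A_k$ are bounded, open and increasing. The closed set $Z=Z(v)$ is increasing in $v$, and
$$\int_{K_z\cap Z}v\ge\tau\qquad\text{for }z\in Z. \tag{7}$$
Use (2) and (7) to enlarge a ball repeatedly, as in (L2). This shows:
$$\text{if }v\le\tfrac12\text{ and }v1_Z=0\text{ a.e. on a ball of radius }R_0,\text{ then }Z=\varnothing. \tag{8}$$
Hence $I<\infty$. Taking $X$ to be a large ball in (1) shows that $J\le I$.

For a fixed ball $D$, write $M\to v$ if $\mu|_{M\cap D}$ converges weakly to $v1_D\,dx$ along some sequence $w\to\infty$. We use the standard large deviation principle for independent fair signs (see [EE]). These random measures satisfy it with speed $N$ and good rate function $H_D(v)$, the integral defining $H$ restricted to $D$. The rate is infinite for measures without a density in $[0,1]$. It has two consequences:

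- An event has probability at least $e^{-(H_D(v)+o(1))N}$ if it eventually holds along every sequence with $M\to v$.
- An event has probability at most $e^{-(a+o(1))N}$ if every subsequential limit $v$ of configurations in it has $H_D(v)\ge a$.

*Step 1: comparison with the continuum automaton.* Suppose $M\to v$.

**(i)** *If $v$ is a profile, $A_k+K\subset D$, and $X\subset A_k$ is compact, then eventually $M\cap X\subset[D]$.*

We induct on $k$. By Dini's theorem, there is a finite union $X'\subset A_{k-1}$ of closed cubes such that $\max_{x\in X}\int_{K_x\setminus X'}v<\tau$. The quantities $\mu(M\cap K_x\setminus X')$ converge to these integrals uniformly on $X$. The induction hypothesis and (5) finish the step.

**(ii)** *Let $0<s<1$, and let $v'$ equal $\min((1-s)v,\frac12)$ on $D$ and $\frac12$ elsewhere. Then $[D]$ eventually avoids a fixed open neighbourhood $O$ of $Z(v')$.*

Let $O$ be the open $\eta$-neighbourhood of $Z(v')$. For $x\in\overline O$ with $K_x\subset D$, (7) gives
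$$\int_{K_x\cap O}v\ge\frac{\tau-C\eta}{1-s}>\tau$$
when $\eta$ is small. By weak convergence and compactness, eventually $\mu(M\cap K_x\cap O)\ge\tau_w$ for all such $x$. So a legal ordering of $[D]$ cannot have a first site in $O$.

*Step 2: lower bounds.* If $Z(v)=\varnothing$, then some $A_k$ contains $B(0,R_0)$. By (i), a large enough fixed ball $D$ eventually nucleates whenever $M\to v$.

Next suppose that $v$ and $X$ satisfy (1). By Dini's theorem, (1) remains true with $Z(v)$ replaced by the complement of a finite union $X'$ of closed cubes inside some $A_k$. By continuity, it then holds with a uniform margin for all $x$ in a small open neighbourhood $U$ of $X$. For large $D$, if $M\to v$, the sites of $U\setminus(M\setminus X')$ eventually form a core. By (i), $D$ has a core.

Since $Q$ contains a lattice translate of $D$, both lower bounds follow.

*Step 3: upper bounds.* Use (3) with $a=I+1$, Corollary 5, and a union bound over the polynomially many sites of $Q$. This reduces the upper bounds to the fixed ball $D=B(0,R')$. Let $M\to v$ along configurations in the relevant event. Take $v'$ and $O$ from (ii), and write $Z=Z(v')$. Note that $\limsup_{s\to0}H(v')\le H_D(v)$.

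For nucleation, pass to a subsequence along which the witnessing balls converge to a ball $B$. By (ii), $v=0$ a.e. on $B\cap Z$. By (8), $Z=\varnothing$. Thus $H(v')\ge I$, and so $H_D(v)\ge I$.

For cores, pass to a subsequence along which the witnesses $Y$ converge in the Hausdorff metric to a compact set $X$. They avoid $M\cap O$. So every weak limit of $\mu|_Y$ has density at most $1_X(1-v'1_Z)$. Put $b=v'1_{Z\cap X}$ and $f(x)=\int_{K_x}b$. Then
$$|K_z\cap X|-f(z)\ge\tau\qquad\text{for }z\in X. \tag{9}$$
It remains to make this inequality strict at small cost.

For $\zeta>0$, let $E_\zeta=\{y:b(y)>0,\ \min_{K_y}f\le\zeta\}$. If $y$ is a density point of $\{b>0\}$, then $f$ is positive throughout the compact set $K_y$. This is because a convex body has positive lower density at each of its points. Hence $|E_\zeta|\to0$ as $\zeta\to0$.

Let $X^\eta=X+B(0,\eta)$. Define $v''$ to be $0$ on $E_\zeta\cup(X^\eta\setminus X)$, to be $(1-s)v'$ on the rest of $X$, and to be $v'$ elsewhere. Then $Z(v'')\subset Z$. Given $x\in X^\eta$, choose $z\in X$ within distance $\eta$ of $x$, and put
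$$f''(x)=\int_{K_x\cap X^\eta}v''1_{Z(v'')} .$$

- If $f(x)\le\zeta$, then $f''(x)=0$. Also $|K_x\cap X^\eta|>\tau$, by (9) and Lemma 3 with $\Gamma=X+x-z$ and $B=B(z-x,\eta)$.
- If $f(x)>\zeta$, then $f''(x)\le f(x)-s\zeta<f(z)$ for small $\eta$, since $f$ is Lipschitz. Also $|K_x\cap X^\eta|\ge|K_z\cap X|$.

In both cases $|K_x\cap X^\eta|-f''(x)>\tau$. So $v''$ and $X^\eta$ satisfy (1). Letting $\eta$, then $\zeta$, then $s$ tend to 0 gives $H_D(v)\ge J$.

*Step 4: $J>0$.* Suppose no light cell lies within $\kappa$ of $Q$. Then $[Q]=\varnothing$. In any nonempty set of initially plus sites of $Q$, a site with largest first coordinate sees mass at most $1/4+C\delta<\tau_w$ of the set. So $Q$ has no core. The probability of having a core is therefore exponentially small, and Step 2 gives $J>0$. ∎

## 5. The speed of the fronts

Fix $0<\varepsilon\le1/10$, and then $\delta$ small in terms of $\varepsilon$. Let $W=B(0,e^{(I+1)N})$. By (3), we can fix $m$ so that whp:

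**(R)** Every ball of radius $\ell^2$ centred in $W$ meets at most $m$ bad cells, and $\xi_x\le N^2$ for all sites $x\in W$.

We assume (R) throughout this section, and take $R$ from Proposition 4. Define
$$S^+=W^c\cup\{x:B(x,R)\text{ nucleates}\},\qquad d^+(x)=\inf_{y\in S^+}\|x-y\| .$$
Let $F^+$ be the union of all connected legal sets of diameter at most $R$. By (L1), $F^+$ lies within $R+\kappa$ of the light cells. Let $S^-,d^-,F^-$ be the minus versions. We have
$$\mu(K_x\cap M\setminus F^+)\ge\tau_w\quad\text{if }x\in M\setminus F^+\text{ and }\operatorname{dist}(x,S^+)>R+\kappa. \tag{10}$$
Otherwise, add $x$ to the union of the connected legal sets of diameter at most $R$ that meet $K_x$. The result is connected and legal, and it lies within $R+\kappa$ of $x$. Its diameter exceeds $R$, because $x\notin F^+$. This contradicts Proposition 4.

**Proposition 7.** Each $x\in M\setminus F^+$ remains minus up to time $(1-2\varepsilon)d^+(x)-3\ell$. The statement with signs exchanged also holds.

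*Proof.* We build a lower barrier for the flipping times that is flat near bad cells.

Let $b$ be a large constant, and let $V$ be the open $(R+4\kappa+b)$-neighbourhood of the bad cells. Consider polygonal paths from $x$ to the $(R+2\kappa+b)$-neighbourhood of $S^+$. Let $T_0(x)$ be the infimum of their $\|\cdot\|$-length outside $V$. Then $T_0$ is 1-Lipschitz for $\|\cdot\|$ and locally constant on $V$.

Cut such a path into pieces, each ending when it first reaches $\|\cdot\|$-distance $\ell$ from its start. By (R), the part of a piece inside $V$ is covered by $m$ sets of bounded diameter. So each complete piece contributes at least $\ell-O(1)$. It follows that $T_0\ge(1-o(1))d^+-2\ell$.

Let $T=(1-\varepsilon)T_0*\psi_b$, where $\psi_b$ is a standard mollifier supported in $B(0,b)$. Then:

- $T\ge(1-2\varepsilon)d^+-3\ell$, and $T=0$ within $R+\kappa$ of $S^+$;
- $\nabla T\in(1-\varepsilon)\Theta$, since $\Theta$ is convex, and $|D^2T|\le C/b$;
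- $T$ is constant on $K_x$ if $x$ is within $R+2\kappa$ of a bad cell.

Let $U(x)$ be the first time at which $x$ is unhappy. We claim that $U\ge T$ on $M\setminus F^+$. There are finitely many counterexamples, since $T=0$ outside $W$. Suppose there is one, and choose it, $x$ say, with $U(x)$ least.

If $y\in M\setminus F^+$ has flipped by time $U(x)$, then $U(y)+\xi_y\le U(x)$. So $y$ is not a counterexample, and $T(y)+\xi_y<T(x)$. Hence every $y\in M\setminus F^+$ with $\xi_y>T(x)-T(y)$ is still minus at time $U(x)$.

If $x$ is within $R+2\kappa$ of a bad cell, this includes all of $K_x\cap M\setminus F^+$. Then $x$ is happy by (10), a contradiction.

Otherwise $K_x$ meets neither $F^+$ nor a bad cell. Put $p=\nabla T(x)$. For $b$ large, $T(x)-T(y)\le p\cdot(x-y)+\delta$ on $K_x$. By (4), $x$ sees minus mass at least $(1+G(p))/4-C\delta$. By Lemma 2, this exceeds $\tau_w$ for small $\delta$, uniformly over $p\in(1-\varepsilon)\Theta$. Again $x$ is happy. ∎

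We record a consequence.

**(NR)** *If no heavy cell lies within $R+2\kappa$ of a site $x$, then $x$ makes no flip from plus to minus up to time $(1-2\varepsilon)d^-(x)-4\ell$.*

Indeed, $K_x$ misses $F^-$. So its initially plus sites remain plus until that time, and their mass is at least $1/2-C\delta>\tau_w$.

Call a point *clear* if it is at distance at least $N^4$ from every bad cell.

**Proposition 8.** Let $a,z$ be clear points with $\|z-a\|\ge2\ell$, and suppose that $B(a,N)$ is plus at time $t$. Put $t'=t+(1+7\varepsilon)\|z-a\|$. If $(1-2\varepsilon)d^-(z)\ge t'+8\ell$, then $B(z,N)$ is plus from time $t'$ on.

*Proof.* *Step 1: a short move.* Suppose that $B(o,N)$ is plus at time $s$, that no bad cell is within $N^{7/2}$ of $o$, and that $(1-2\varepsilon)d^-(o)\ge s+5\ell$. We show that if $\|o'-o\|\le N^3$, then $B(o',N)$ is plus at time $s+(1+3\varepsilon)N^3$. We consider only times up to this one, and sites within $CN^3$ of $o$. By (NR), none of these sites flips from plus to minus.

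Choose a norm $\|\cdot\|'$, smooth away from 0, with
$$(1+\varepsilon)\|\cdot\|\le\|\cdot\|'\le(1+2\varepsilon)\|\cdot\| .$$
Put $f(x)=s+\|x-o\|'$. Its gradient lies in the compact set $(1+2\varepsilon)\Theta\setminus\operatorname{int}((1+\varepsilon)\Theta)$, on which $G<4\tau-1$. Its Hessian is $O(1/N)$ outside $B(o,N/2)$.

We prove by induction on $f(x)$ that $x$ is plus by time $f(x)+\xi_x$. Only sites $x\in M\setminus B(o,N)$ need an argument. At any time from $f(x)$ on, each minus site $y\in K_x$ belongs to $M$. By induction it also satisfies
$$\xi_y>f(x)-f(y)\ge\nabla f(x)\cdot(x-y)-\delta .$$
By (4), these sites have mass less than $\tau_w$ when $\delta$ is small. So $x$ is unhappy from time $f(x)$ until it flips, which completes the induction. Since $\xi_x\le N^2$, the short move follows.

*Step 2: a route around the bad cells.* Divide $[a,z]$ at points $a=z_0,\dots,z_k=z$, with $k\ge2$, into pieces of $\|\cdot\|$-length between $\ell$ and $2\ell$. We choose clear points $a_j$ such that

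- $a_0=a$, $a_k=z$ and $\|a_j-z_j\|\le\varepsilon\ell$;
- each segment $[a_{j-1},a_j]$ stays farther than $N^{7/2}$ from all bad cells.

To see that this is possible, suppose $a_{j-1}$ has been chosen. The hypothesis on $d^-(z)$ keeps the route inside $W$, so at most $m$ bad cells matter. Each excludes a ball of radius $O(N^4)$ and a cone of aperture $O(N^{-1/2})$ with vertex $a_{j-1}$. Since $d\ge2$, the excluded choices of $a_j$ have volume $o(\ell^d)$. When choosing $a_{k-1}$, also exclude the corresponding cones with vertex $z$.

Follow this route by short moves. The ball $B(a_j,N)$ is then plus by time
$$t_j=t+(1+7\varepsilon)\|z_j-a\| .$$
Each move is permitted, because every point $o$ of the $j$th segment satisfies
$$(1-2\varepsilon)d^-(o)\ge t'+8\ell-\|z-z_j\|-3\ell\ge t_j+5\ell .$$
Finally, the sites of $B(z,N)$ form a core, so they stay plus. ∎

Tile $\mathbb R^d$ by half-open cubes of side $\ell$, called *blocks*. A block is *clean* if no heavy cell lies within $\ell^{d+2}$ of it.

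**Lemma 9.** Let $Q\subset\frac12W$ be a clean block.

1. If $Q$ has a core, then some core in $Q$ is plus from time $\ell^{d+1}$ on.
2. If $Q$ nucleates, then $B(a,N)$ is plus at time $\ell^{d+1}$ for some clear point $a$ within distance $\ell$ of $Q$.

*Proof.* By the minus version of (L1), $d^-\ge c\ell^{d+2}$ within distance $2\ell$ of $Q$. By (NR), no site there flips from plus to minus by time $\ell^{d+1}$.

Consider a legal set within distance $\ell$ of $Q$. Once the predecessors of one of its sites are plus, that site is plus within a further time $N^2$. So the whole set is plus by time $O(N^3\ell^d)\le\ell^{d+1}$.

For the first claim, apply this to $[Q]$. For the second, use (L2) to enlarge the witnessing ball to radius $\ell$. By (R), the enlarged ball contains $B(a,N)$ for some clear point $a$. ∎

## 6. Proof of Theorem 1

### The nuclei

Let $q$ be the probability that a block nucleates, and put $L=\ell(2q)^{-1/d}$. By Proposition 6, $L=e^{(I/d+o(1))N}$.

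Distinct blocks are independent. By Harris's inequality, a block nucleates for both signs with probability at most $q^2$. So the centres of nucleating blocks, divided by $L$ and marked by their signs, converge to a unit-intensity Poisson process with independent fair signs. These objects do not depend on $\varepsilon,\delta,m,R$.

For any fixed choice of those parameters as in Section 5, the following two facts hold whp, for both signs, within any fixed multiple of $L$ from the origin. That region meets $O(1/q)$ blocks.

**(N1)** *Every nucleating block is clean.* Nucleation is decreasing in $M$, and failing to be clean is increasing in $M$. By Harris's inequality, both occur with probability at most $q\cdot o(1)$.

**(N2)** *Every point of $S^+$ lies in a nucleating block.* Let $q_0$ be the probability that $B(0,R+2d)$ nucleates. A block contains at least a constant times $\ell^d$ disjoint lattice translates of this ball. Since $q\to0$, it follows that $q_0=O(q\ell^{-d})$.

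Now consider the balls of radius $R$ that cross the boundary of a given block. Each is contained in one of a fixed family of $O(\ell^{d-1})$ such translates. So the probability that one of them nucleates is $O(q/\ell)$. A union bound over the blocks proves (N2).

### Part (a)

Let $r_iL$ be the $\|\cdot\|$-distance from $Lx_i$ to the nearest centre of a nucleating block of either sign. Given any error probability, choose $0<\eta<A$ so that the following holds outside an event of that probability, for large $w$. For every $i$, we have $\eta<r_i<A$, and there is no second marked centre within $\|\cdot\|$-distance $(r_i+\eta)L$ of $Lx_i$.

Take $\varepsilon=\eta/(20A)$, and assume (R), (N1) and (N2). Fix $i$, and suppose by symmetry that the nearest block nucleates plus. It suffices to show that whp $B(Lx_i,e^{\alpha N})$ becomes permanently plus.

Put $B^*=B(Lx_i,2e^{\alpha N})$ and $t_*=(r_i+\eta/2)L$. The radius of $B^*$ is $o(L)$, since $\alpha<I/d$. By (N2), every $z\in B^*$ satisfies
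$$(1-2\varepsilon)d^-(z)\ge(1-2\varepsilon)(r_i+\eta-o(1))L\ge t_*+8\ell .$$
The point $a$ supplied by Lemma 9 for the nearest block satisfies
$$\ell^{d+1}+(1+7\varepsilon)\|z-a\|\le t_* .$$
By Proposition 8, every clear site of $B^*$ is plus from time $t_*$ on. By Proposition 7, every minus site of $B^*$ at time $t_*$ lies in $M\cup F^-$.

It remains to treat the sites that are not clear. Since $d\alpha<J$, Proposition 6 shows that whp no axis-parallel cube of side $\ell$ centred at a point of $\mathbb Z^d\cap B^*$ has a minus core. Assume this.

Let $\mathcal C$ be a connected component of the non-clear sites that meets $B(Lx_i,e^{\alpha N})$. By (R), its diameter is $O(N^4)$. Sites outside $\mathcal C$ that are adjacent to it are plus from time $t_*$ on. Put $Y=\mathcal C\cap(M\cup F^-)$.

By the minus version of (10), each site of $\mathcal C\setminus Y$ has neighbours of total mass at least $\tau_w$ outside $M\cup F^-$. So none of the sites of $\mathcal C\setminus Y$ can be the first of them to turn minus after $t_*$. They all stay plus.

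The set $Y$ contains no core. Indeed, $F^-\cap\mathcal C$ lies in the minus version of $[Q]$ for any cube $Q$ containing the $(R+\kappa)$-neighbourhood of $\mathcal C$. A core in $Y$ would therefore give one of our cubes a minus core.

Hence $Y$ can be ordered as $y_1,y_2,\dots$ with
$$\mu\big(K_{y_j}\cap\{y_j,y_{j+1},\dots\}\big)<\tau_w\quad\text{for all }j .$$
Once $y_1,\dots,y_{j-1}$ are permanently plus, $y_j$ is unhappy whenever it is minus. It is happy whenever it is plus, because $\tau_w<1/2$. So it too becomes permanently plus. Thus all of $\mathcal C$ becomes permanently plus, which proves (a).

### Part (b)

The lower bound follows from (a) with $x_1=0$.

For the upper bound, assume $\eta<1$ and put $r=e^{(J+\eta/2)N/d}$. Consider the $2^d$ axis-parallel cubes of side $r$ with a vertex at the origin. Each contains $e^{(J+\eta/2-o(1))N}$ blocks at mutual distances greater than $3\ell^{d+2}$.

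By Harris's inequality and Proposition 6, each of these blocks is clean and has a core with probability at least $e^{-(J+o(1))N}$. Within one cube these events are independent. By Lemma 9, whp each of the $2^d$ cubes contains a site that is permanently plus from time $\ell^{d+1}$ on. By symmetry, each also contains a permanently minus site.

Any axis-parallel cube of side at least $2r$ that contains the origin contains one of these $2^d$ cubes. So at all large times, a monochromatic cube containing the origin has at most $CNr^d\le e^{(J+\eta)N}$ sites. ∎
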